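# The Price of Making Approximation Algorithms Differentially Private

Claude

*Autonomous unpublished manuscript*

## Abstract

Suppose a function of sensitivity 1 can be efficiently approximated to within $\alpha$. With unlimited resources, it can be released under $\epsilon$-differential privacy with error $O(1/\epsilon)$. The known transformations of approximation algorithms give efficiency and privacy together, but with error $O(\alpha/\epsilon)$, the product of the two errors. Can a better transformation achieve their sum?

We show that it cannot, even if it is designed for the function at hand. For all constants $\alpha\ge4$ and $\epsilon\le1/10$, we construct a real-valued function of sensitivity 1, defined on all $n$-bit streams, that can be approximated to within $\alpha$ in one pass and polylogarithmic space. Every private algorithm for it with error below $\alpha/(120\epsilon)$ needs $n^{\Omega(1)}$ space or passes. This result is unconditional, and the bound on the error is optimal up to a constant factor.

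For sublinear-time algorithms we determine the whole trade-off. If the non-private algorithm makes $q\ge\mathrm{poly}(\alpha/\epsilon)$ queries and the private one may make $Q\ge\mathrm{poly}(q)$, the optimal worst-case error is
$$\Theta\Big(\alpha+\frac1\epsilon+\frac{\alpha}{\epsilon}\cdot\frac{\log q}{\log Q}\Big).$$
In contrast, every *deterministic* $q$-query algorithm can be made private with error $O(\alpha+1/\epsilon)$ and $q^3$ queries. Finally, under cryptographic assumptions, polynomial-time algorithms must lose a factor $(1/\epsilon)^{1-\zeta}$ for every constant $\zeta>0$.

## 1 Introduction

An algorithm that analyzes a large and sensitive dataset has two reasons to be inaccurate. It cannot afford to compute the exact answer, and it must add noise to protect the data. Each source of error is well understood on its own. This paper is about how they combine.

Tětek [Tět22] and Blocki, Grigorescu, Mukherjee and Zhou [BGMZ22] gave general methods for making an approximation algorithm private when the approximated function has low sensitivity. Both methods add enough noise to hide the error of the algorithm, as if that error were part of the sensitivity. An algorithm with error $\alpha\ge1$ thus becomes a private algorithm with error about $\alpha/\epsilon$. To end up with accuracy $\rho$, one has to run the original algorithm with accuracy $\epsilon\rho$.

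This is acceptable if accuracy can be tuned cheaply. It is expensive if the complexity is exponential in $1/\rho$, and it is not an option if only one level of accuracy is available. The loss also looks avoidable, since the true answers on neighboring inputs differ by at most 1. Blocki et al. ask when an approximation algorithm can be made private, and they note that algorithms which cannot be tuned fall outside their framework.

We show that the loss is inherent in general. For some functions, an efficient private algorithm has to behave as if the sensitivity were as large as the approximation error. Our lower bounds concern fixed functions, with no promise on the input and no oracle, and they apply to all algorithms within the resource bound. The functions are constructed for this purpose, and we make no claim about specific natural problems.

### 1.1 High-level view of the results

**Small space.** Our main result is the following.

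**Theorem 11 and Corollary 19, simplified version.** *Let $\alpha\ge4$ and $\epsilon\le1/10$. For infinitely many $n$, there is a function $g:\{0,1\}^n\to\mathbb R$ of sensitivity 1 that has a one-pass $\alpha$-approximation in space $\log^{O(1)}n$. For every $(\epsilon,\epsilon)$-differentially private streaming algorithm for $g$ with error below $\alpha/(120\epsilon)$, the space times the number of passes is $n^{\Omega(\epsilon/\alpha)}$.*

Thus the transformation of [Tět22] is optimal up to a constant factor in the error. The theorem itself is a reduction: it turns any small-space private algorithm for $g$ into a private mechanism for a quantity of sensitivity about $\alpha/2$. Other lower bounds transfer through it as well. Failure probability $\beta$ requires error $\Omega(\alpha\log(1/\beta)/\epsilon)$, and releasing $k$ values requires error $\Omega(\alpha\sqrt k/\epsilon)$. The last bound gives an unbounded gap even for $\epsilon=1$.

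**Few queries.** In the query model, additional resources do help, and we determine by how much.

**Theorem 14, simplified version.** *Let $q\ge\mathrm{poly}(\alpha/\epsilon)$ and $Q\ge\mathrm{poly}(q)$. In the worst case over functions of sensitivity 1 with a $q$-query $\alpha$-approximation, the best private $Q$-query algorithm has error $\Theta\big(\alpha+\frac1\epsilon+\frac{\alpha\log q}{\epsilon\log Q}\big)$.*

Error $O(\alpha+1/\epsilon)$ therefore costs $q^{\Theta(\min(\alpha,1/\epsilon))}$ queries, which can be $2^{q^{\Omega(1)}}$. Such a separation needs the non-private algorithm to be randomized.

**Theorem 15, simplified version.** *If a function of sensitivity 1 has a deterministic $q$-query $\alpha$-approximation, it has an $\epsilon$-differentially private algorithm with error $2\alpha+O(1/\epsilon)$ and $q^3$ queries.*

**Polynomial time.** Here we need assumptions, the main one being indistinguishability obfuscation.

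**Theorem 18, simplified version.** *For every constant $\zeta>0$, some function of sensitivity 1 has a deterministic polynomial-time $\alpha$-approximation, but no polynomial-time private algorithm with error $\alpha/\epsilon^{1-\zeta}$. Here $\alpha=1/\epsilon=n^{\Theta(1)}$.*

### 1.2 Our techniques

**Cones and splices.** Let the input consist of an address $a$ and a table $T$, and promise for now that $T$ is within about $\alpha$ of a 1-Lipschitz function $G$. The task is to approximate $G(a)$. Without privacy, one reads $T(a)$.

A *cone* is a table that has value $v$ at $a$ and decreases with slope 1. Take a random neighbor $a'$ of $a$. We *splice* the cone of height $v$ at $a$ with the cone of height $v+\alpha/2$ at $a'$, using at each point the cone whose apex is closer. An algorithm holding $a$ is unlikely to find an entry where the splice differs from the first cone. The same holds for $a'$ and the second cone. But a private algorithm must behave similarly on $a$ and $a'$. Each change of $\alpha/2$ in the height therefore changes its output distribution by only about $\epsilon$.

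**Removing the promise.** The main difficulty is to obtain a function defined on all inputs. The promise concerns the whole table, and a cheap algorithm must be able to check it. We therefore encode the table together with a probabilistically checkable proof of the promise, and multiply the function by the probability that the proof is accepted.

The proof must not help the private algorithm to locate the splice, so it has to be zero knowledge. The encoding must also allow local decoding, and all honest queries must be non-adaptive so that one pass suffices. Section 3 gives a short construction with these properties.

**Streams and circuits.** For streams, we index the table by a short linear sketch of $a$ and split the encoding between two parts of the stream. A lifting theorem then turns space into queries. For polynomial time, the table is an obfuscated circuit, and a list-recoverable code hides the location of the splice.

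**Upper bounds.** In both positive results, we define a Lipschitz function $h$ within $O(\alpha)$ of $g$ that can be approximated much more accurately than $g$ itself. For a deterministic algorithm, $h(x)$ is the value of a linear program that selects a fractional certificate for $x$. Subgradient ascent solves it in a number of steps independent of $n$.

### 1.3 Related work

The transformations of [Tět22, BGMZ22] are our starting point. Gogate, Tomashevsky and Zhou [GTZ26] study the analogous question for continual release.

Dinur, Stemmer, Woodruff and Zhou [DSWZ23] gave the first separation between private and non-private space. It uses cryptographic assumptions and a high-dimensional output. Epasto, Lyu and Manurangsi [ELM26] gave an unconditional separation for natural problems, such as counting distinct elements. It concerns user-level privacy under continual release, with a promise on the stream. Blocki, Fichtenberger, Grigorescu and Mukherjee [BFGM24] showed that privacy and sublinear time can be incompatible for a problem based on marginals. These results rely on the release of many values. To our knowledge, no superpolynomial separation in space or queries was known for a single everywhere-defined function of low sensitivity. Earlier computational separations, such as [DNRRV09, BCV16], also concern large outputs.

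Lipschitz filters and privacy wrappers [JR13, LLRV23, LRSS25] evaluate an untrusted black-box function privately. The query lower bounds in [LLRV23, LRSS25] are the closest precursors of our argument with cones. They depend on the function being accessible only as a black box.

Section 3 builds on zero-knowledge PCPs [KPT97, IW14, GOS25], on the use of random low-degree extensions for hiding [AW09, CFGS18], and on the test for vanishing on a grid from [BS08]. Adding a proof to remove a promise is related to the cheat sheets of [ABK16]. Ghazi et al. [GIKKM23] combined obfuscation with witness-indistinguishable proofs to separate computational from statistical privacy. We credit further ingredients where they are used.

## 2 Preliminaries

### 2.1 Differential privacy

Inputs are bit strings, $|x-y|$ is the Hamming distance, and two inputs are neighbors if they differ in one bit. A function has *sensitivity* $\tau$ if its values on neighbors differ by at most $\tau$.

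For distributions $P,P'$, we write $P\approx_{\epsilon,\delta}P'$ if $P(E)\le e^\epsilon P'(E)+\delta$ and $P'(E)\le e^\epsilon P(E)+\delta$ for all events $E$. This implies that the total variation distance satisfies $\mathrm{TV}(P,P')\le\epsilon+\delta$. An algorithm $M$ is *$(\epsilon,\delta)$-differentially private* if $M(x)\approx_{\epsilon,\delta}M(x')$ for all neighbors. We omit $\delta$ when it is 0 [DMNS06].

We write $\|X\|_2=\mathbb E[X^2]^{1/2}$. An algorithm $A$ is an *$\alpha$-approximation* of $g$ if $\|A(x)-g(x)\|_2\le\alpha$ for all $x$. Of private algorithms we ask less: $M$ has *error* $E$ if $\mathbb P[|M(x)-g(x)|>E]\le1/3$ for all $x$. If $g=0$ on the support of a distribution $\mathcal D$ and $g=R$ on the support of $\mathcal D'$, then
$$M\text{ has error less than }R/2\quad\Longrightarrow\quad \mathrm{TV}(M(\mathcal D),M(\mathcal D'))\ge1/3.\tag{1}$$

We use the zero-symmetric Pareto mechanism in the following form. Appendix A verifies the constants.

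**Lemma 1 ([Tět22]).** *Let $A$ be a $\sigma$-approximation of a function of sensitivity $\tau$. Let $Y$ be independent with density $\frac1{2s}(1+|y|/s)^{-2}$, where $s=4(\sigma+\tau)/\epsilon$. Then $A+Y$ is $\epsilon$-differentially private, and $\mathbb P[|Y|>9s]=1/10$.*

The *cost* of a streaming algorithm is its number of passes times its number of bits of memory. Our lower bounds allow arbitrary position-dependent transitions and free access to an unlimited random string. The output may be any function of the final memory and that string. Only the output has to be private.

### 2.2 Polynomials and communication

Let $\mathbb F=\mathbb F_p$ and $\Gamma=\{0,\dots,\ell-1\}\subseteq\mathbb F$, and put $Z(t)=\prod_{i\in\Gamma}(t-i)$. Degree means total degree. For $w\in\Gamma^j$, let $\chi_w$ be the product of univariate Lagrange polynomials that is 1 at $w$ and 0 on the rest of $\Gamma^j$. Its degree is below $j\ell$, and $Z(z_i)$ divides $(z_i-w_i)\chi_w(z)$. By division with remainder, every polynomial $P$ vanishing on $\Gamma^j$ can be written as
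$$P=\sum_i Z(z_i)V_i,\qquad\deg V_i\le\deg P.\tag{2}$$

**Fact 2 (Low-degree test, [RS96]).** *Let $p\ge D+2$ be prime and $f:\mathbb F^j\to\mathbb F$. Pick uniform $x,y$ and check that the values $f(x+ty)$, $t=0,\dots,D+1$, fit a univariate polynomial of degree at most $D$. Polynomials of degree at most $D$ always pass. If $f$ fails with probability $\eta<1/(2(D+2)^2)$, it agrees with such a polynomial on all but a $2\eta$ fraction of the points.*

For $X,Y\in(\mathbb F_2^b)^N$, let $\mathrm{IP}(X,Y)\in\{0,1\}^N$ be the string of blockwise inner products.

**Fact 3 (Lifting, [CFKMP21, Theorem 5.1], extending [GPW17]).** *There is a constant $c$ such that the following holds for $N\ge2$ and $b=\lceil c\log N\rceil$. Let Alice hold $X$ and Bob hold $Y$, and consider a protocol that communicates $K\le2bN$ bits. There is a randomized decision tree with $O(K/b+1)$ queries whose output on any $z\in\{0,1\}^N$ is within total variation distance $1/N$ of the transcript on a uniform pair $(X,Y)\in\mathrm{IP}^{-1}(z)$.*

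## 3 Sealed tables

In this section we encode a table so that its validity can be checked locally, while a few bits of the encoding reveal only a few entries. We need two lemmas on polynomials. The first is the argument of Aaronson and Wigderson [AW09], on a general grid.

**Lemma 4.** *For every $Y\subseteq\mathbb F^j$ there is $B\subseteq\Gamma^j$ with $|B|\le|Y|$ and the following property. For every $w\in\Gamma^j\setminus B$, some polynomial $e_w$ of degree at most $2j\ell$ vanishes on $Y$ and agrees with $\chi_w$ on $\Gamma^j$.*

*Proof.* Choose $B$ so that the restrictions $\chi_b|_Y$, $b\in B$, form a basis of the span of all the restrictions $\chi_w|_Y$. For $w\notin B$, write $\chi_w|_Y=\sum_{b\in B}c_b\chi_b|_Y$ and take $e_w=\chi_w\cdot(\chi_w-\sum_bc_b\chi_b)$. ∎

The second lemma is a local version of (2).

**Lemma 5.** *For every $Y\subseteq\mathbb F^j$ there is $Y^*\subseteq\mathbb F^j$ with $|Y^*|\le2jp|Y|^2$ and the following property. Every polynomial $P$ of degree at most $D<p$ that vanishes on $\Gamma^j\cup Y^*$ equals $\sum_iZ(z_i)W_i$ for polynomials $W_i$ that have degree at most $D+2j\ell$ and vanish on $Y$.*

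*Proof.* Take $B$ and $e_w$ from Lemma 4. Let $Y^*$ consist of $Y$ and the lines
$$\{(y_1,\dots,y_{i-1},t,b_{i+1},\dots,b_j):t\in\mathbb F\},\qquad y\in Y,\ b\in B,\ i\in[j].$$
The polynomial $e=\sum_{w\notin B}e_w$ vanishes on $Y$, and $1-e-\sum_{b\in B}\chi_b$ vanishes on the grid. By (2), we can write
$$1=e+\sum_{b\in B}\chi_b+\sum_iZ(z_i)U_i,\qquad P=\sum_iZ(z_i)V_i,$$
with $\deg U_i\le2j\ell$ and $\deg V_i\le D$. For $b\in B$, define polynomials $P_{b,i}$ by
$$(z_i-b_i)P_{b,i}(z)=P(z_1,\dots,z_i,b_{i+1},\dots,b_j)-P(z_1,\dots,z_{i-1},b_i,\dots,b_j).$$
Since $P(b)=0$, telescoping gives $P=\sum_i(z_i-b_i)P_{b,i}$. Since $D<p$, the restriction of $P$ to each line above is the zero polynomial in $t$. Hence every $P_{b,i}$ vanishes on $Y$. Now put
$$W_i=eV_i+PU_i+\sum_{b\in B}\frac{(z_i-b_i)\chi_b}{Z(z_i)}P_{b,i}.$$
Each term is a polynomial of degree at most $D+2j\ell$ that vanishes on $Y$. Multiplying the expression for 1 by $P$ shows that $\sum_iZ(z_i)W_i=P$. ∎

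Let $\ell\ge2$ and $1\le R\le\ell$, and let $S$ be a set of size at most $2^\ell$. A *table* is a map $T:S\to\{0,\dots,R\}$. Fix a collection of *forbidden* quadruples $(s,s',i,i')$. A table is *valid* if no forbidden quadruple has $T(s)=i$ and $T(s')=i'$. We assume that the zero table is valid. All implicit constants below are absolute.

**Theorem 6.** *There is a randomized encoding $\mathrm{Enc}$ of valid tables by strings of length $n_0$, where $2^\ell\le n_0\le2^{O(\ell)}$. Moreover, every string $\pi\in\{0,1\}^{n_0}$ has a valid table $T_\pi$ and a weight $\omega_\pi\in[0,1]$, and the following hold.*

*(a) If $\pi$ is in the support of $\mathrm{Enc}(T)$, then $T_\pi=T$ and $\omega_\pi=1$.*

*(b) There is a randomized procedure $\mathrm{Read}^\pi(s)$ with values in $\{0,\dots,R\}$ that makes $\ell^{O(1)}$ non-adaptive queries to $\pi$. For all $\pi$ and $s$, it satisfies $|\mathbb E[\mathrm{Read}^\pi(s)]-\omega_\pi T_\pi(s)|\le1/2$.*

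*(c) For every set $J$ of positions there is $B(J)\subseteq S$ of size at most $\ell^{O(1)}|J|^2$ such that the distribution of $\mathrm{Enc}(T)|_J$ depends only on $T|_{B(J)}$.*

*Proof.* **The encoding.** Let $d=\lceil\ell/\log_2\ell\rceil\le\ell$, identify $S$ with a subset of $\Gamma^d$, and extend tables by zero to $\Gamma^d$. Take a prime $p\in[100\ell^3,200\ell^3]$ and a non-square $\nu\in\mathbb F$. Let $N_i(t)$ be the product of $t-i'$ over $i'\in\{0,\dots,R\}\setminus\{i\}$. For a polynomial $f$ in $d$ variables of degree at most $2\ell^2$, define $P_f=P_1^2-\nu P_2^2$, where
$$P_1(z,z')=\prod_{i=0}^R(f(z)-i),\qquad P_2(z,z')=\sum_{(s,s',i,i')\text{ forbidden}}\chi_s(z)\chi_{s'}(z')N_i(f(z))N_{i'}(f(z')).$$
The degree of $P_f$ is at most $10\ell^3$. Its value at $(z,z')$ depends on $f$ only through $f(z)$ and $f(z')$, and it is zero exactly when $P_1$ and $P_2$ are both zero. So $P_f$ vanishes on $\Gamma^{2d}$ exactly when $f$ maps $\Gamma^d$ into $\{0,\dots,R\}$ and $f|_S$ is valid.

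To encode $T$, choose $f$ uniformly among the polynomials of degree at most $2\ell^2$ that agree with $T$ on $\Gamma^d$. Then choose $(W_1,\dots,W_{2d})$ uniformly among the tuples of polynomials of degree at most $12\ell^3$ with
$$P_f(y)=\sum_{i=1}^{2d}Z(y_i)W_i(y).\tag{3}$$
Such tuples exist by (2). The encoding lists, in binary, all values of $f$ and of the $W_i$. Its length is at least $p^d\ge2^\ell$ and at most $p^{O(d)}=2^{O(\ell)}$.

**Reading.** Any string $\pi$ describes $2d+1$ functions, with entries read modulo $p$. Call $\pi$ *sound* if these agree, each on all but a $1/(100\ell^2)$ fraction of the points, with polynomials $f,W_i$ of the prescribed degrees that satisfy (3). By the Schwartz–Zippel lemma, these polynomials are unique. Let $T_\pi=f|_S$ if $\pi$ is sound, and $T_\pi=0$ otherwise.

One round of the verifier applies Fact 2 to each function and checks (3) at a uniform point. Suppose $\pi$ is not sound. If some function is far from all polynomials of its degree, the round rejects with probability $\ell^{-O(1)}$. Otherwise, the nearby polynomials violate (3), an identity of degree at most $13\ell^3$. The round then rejects with probability at least $1-0.13-(2d+1)/(100\ell^2)\ge1/2$. Let $\omega_\pi$ be the probability that $\ell^{O(1)}$ independent rounds all accept, with enough rounds that $\omega_\pi\le1/(2R)$ whenever $\pi$ is not sound. This gives (a).

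To decode at $s$, pick a uniform $y$, read the first function at $s+ty$ for $t=1,\dots,2\ell^2+1$, and interpolate to $t=0$. If $\pi$ is sound, the result is $T_\pi(s)$ with probability at least $0.97$. The plurality of $O(\log 2R)$ repetitions is correct with probability at least $1-1/(2R)$.

The procedure Read runs the verifier and the decoder independently. It returns the decoded value if the verifier accepts and the value is in $\{0,\dots,R\}$, and 0 otherwise. For sound $\pi$, (b) follows from the success probability of the decoder. For other $\pi$, both numbers in (b) lie in $[0,1/2]$.

**Hiding.** Let $Y_0\subseteq\mathbb F^d$ and $Y\subseteq\mathbb F^{2d}$ be the points at which $J$ touches $f$ and the $W_i$, respectively. Take $Y^*$ from Lemma 5. Let $Y_1$ consist of $Y_0$ and both halves of every point of $Y^*$. Apply Lemma 4 to $Y_1$, and let $B(J)$ be the intersection of the resulting set with $S$. Its size is at most $|J|+8dp|J|^2$.

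Let $T,T'$ be valid and agree on $B(J)$, and let $(f,W)$ be a random encoding of $T$. Put
$$f'=f+\sum_{w\in S\setminus B(J)}(T'(w)-T(w))e_w.$$
Then $f'$ is a uniform extension of $T'$, and it agrees with $f$ on $Y_1$. Hence $P_{f'}-P_f$ vanishes on $\Gamma^{2d}\cup Y^*$. By Lemma 5, it equals $\sum_iZ(y_i)W_i^\circ$, where the $W_i^\circ$ vanish on $Y$ and have degree at most $10\ell^3+4d\ell\le12\ell^3$. Choose $W^\circ$ as a function of $f$.

Given $f$, the tuple $W+W^\circ$ is a uniform solution of (3) for $f'$. Thus $(f',W+W^\circ)$ is distributed as $\mathrm{Enc}(T')$, and it agrees with $(f,W)$ on $J$. ∎

Hiding extends to adaptive queries. For a tuple $\mathbf T$ of valid tables, let $\mathrm{Enc}(\mathbf T)$ be the concatenation of independent encodings.

**Lemma 7.** *Fix a randomized $Q$-query decision tree $D$ and a tuple $\mathbf T$ of valid tables. There is a random set $B\subseteq S$ of size at most $\ell^{O(1)}Q^2$ such that, for every tuple $\mathbf T'$ of valid tables,*
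$$\mathrm{TV}\big(D(\mathrm{Enc}(\mathbf T)),D(\mathrm{Enc}(\mathbf T'))\big)\le\mathbb P[\mathbf T\text{ and }\mathbf T'\text{ differ at some point of }B].$$

*Proof.* Fix the coins of $D$. A leaf is reached exactly when certain sets of positions $J_1,J_2,\dots$ in the encodings take certain values. Assign the set $\bigcup_jB(J_j)$ to the leaf. If $\mathbf T$ and $\mathbf T'$ agree on this set, the leaf has the same probability under both. So we may take $B$ to be the set of the leaf reached on $\mathrm{Enc}(\mathbf T)$, and average over the coins. ∎

## 4 Algorithms with small space

We define the hard function in a form that also serves for query algorithms. Its parameters are positive integers $m,k,L$ and $r\le\Delta$. Put $R=L\Delta$ and $\kappa=\Delta+r$, and assume $m\ge R$. Let $H$ be an $\ell\times m$ matrix over $\mathbb F_2$ with $\ell\ge\max(R,2)$, in which any $4R$ or fewer columns are linearly independent.

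On $S=\mathbb F_2^\ell$, consider the metric
$$\mathrm{dist}(s,s')=\min\{|U|:U\subseteq[m],\ s+s'=H1_U\},$$
which may take the value $\infty$. Call a table valid if $T(s)\le T(s')+\mathrm{dist}(s,s')+\kappa$ for all $s,s'$, and apply Theorem 6. For every string $\pi$, the function
$$G_\pi(s)=\min_{s'}\big(T_\pi(s')+\mathrm{dist}(s,s')\big)$$
is 1-Lipschitz, has values in $[0,R]$, and satisfies $T_\pi-\kappa\le G_\pi\le T_\pi$.

The input consists of $a\in\mathbb F_2^m$ and strings $\pi^{c,j}\in\{0,1\}^{n_0}$ for $c\in[R]$ and $j\in[k]$. We define $g=(g_1,\dots,g_k)$ by
$$g_j=\frac1R\sum_{c=1}^R\omega_{\pi^{c,j}}\,G_{\pi^{c,j}}(Ha).\tag{4}$$

**Lemma 8.** *Each $g_j$ has sensitivity 1. It has a $(\kappa+1)$-approximation that computes $Ha$ and then makes $\ell^{O(1)}$ non-adaptive queries.*

*Proof.* Flipping a bit of $a$ changes each summand by at most 1. Flipping any other bit changes at most one summand, by at most $R$.

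To approximate $g_j$, average $R^2$ independent copies of $\mathrm{Read}^{\pi^{c,j}}(Ha)$, each with a fresh uniform $c$. The bias is at most $\kappa+1/2$, and the standard deviation is at most $1/2$. ∎

For $v\in\{0,\dots,R\}$, the *cone* $\Lambda_{a,v}(s)=\max(0,v-\mathrm{dist}(Ha,s))$ is a 1-Lipschitz table. So if all the strings $\pi^{c,j}$, $c\in[R]$, encode $\Lambda_{a,v}$, then $g_j=v$ at the address $a$.

Let $a'=a+1_I$ with $|I|=r$, and let $|v-v'|\le\Delta$. The *splice* of $\Lambda_{a,v}$ and $\Lambda_{a',v'}$ is the table that equals $\Lambda_{a,v}(s)$ if $\mathrm{dist}(Ha,s)\le\mathrm{dist}(Ha',s)$, and $\Lambda_{a',v'}(s)$ otherwise.

**Lemma 9.** *The splice $T$ is valid and is within $\kappa$ of both cones. If $T(s)\ne\Lambda_{a,v}(s)$, then $s=H(a+1_U)$ for a set $U$ with $|U|\le2R$ and $|U\cap I|\ge r/2$. The same holds with $(a',v')$ in place of $(a,v)$.*

*Proof.* The cones differ by at most $\Delta+r=\kappa$ everywhere. Their maximum $\bar\Lambda$ is 1-Lipschitz and satisfies $\bar\Lambda-\kappa\le T\le\bar\Lambda$. This proves the first claim.

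Suppose $T(s)\ne\Lambda_{a,v}(s)$. Then $\mathrm{dist}(Ha',s)\le\mathrm{dist}(Ha,s)$. The smaller distance is below $R$, as otherwise both cones vanish at $s$. Let $U'$ be a set attaining $\mathrm{dist}(Ha',s)$, and put $U=U'\triangle I$. Then $s=H(a+1_U)$ and $|U|\le R+r\le2R$. Also,
$$|U|\ge\mathrm{dist}(Ha,s)\ge|U'|=|U|+r-2|U\cap I|,$$
so $|U\cap I|\ge r/2$. We used only the weak inequality between the distances, so the argument also applies to $(a',v')$. ∎

The next lemma is the heart of the lower bounds. For $u\in\{0,\dots,L\}^k$, write $\mathbf\Lambda_{a,u}=(\Lambda_{a,\Delta u_1},\dots,\Lambda_{a,\Delta u_k})$.

**Lemma 10.** *For each $a\in\mathbb F_2^m$, let $M_a$ be a randomized map on $\{0,1\}^{kn_0}$. Assume that*

1. *$M_a(\pi)\approx_{\epsilon,\delta}M_{a'}(\pi)$ for all $\pi$ whenever $|a-a'|=r$;*
2. *for each $a$, some randomized $Q$-query decision tree is within total variation distance $\gamma_0$ of $M_a$ on every $\pi$.*

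*Let $F(u)$ be the distribution of $M_a(\mathrm{Enc}(\mathbf\Lambda_{a,u}))$ for uniform $a$. If $\|u-u'\|_\infty\le1$, then*
$$F(u)\approx_{\epsilon,\,\delta+(1+e^\epsilon)\gamma}F(u'),\qquad\text{where }\gamma=2\gamma_0+\ell^{O(1)}Q^2(8R/m)^{\lceil r/2\rceil}.$$

*Proof.* Let $I$ be a uniform $r$-subset of $[m]$, independent of $a$, and let $a'=a+1_I$. Let $\mathbf T$ be the coordinatewise splice of $\mathbf\Lambda_{a,u}$ and $\mathbf\Lambda_{a',u'}$.

Fix $a$, and apply Lemma 7 to the tree for $a$ and the tuple $\mathbf\Lambda_{a,u}$. The resulting set $B$ is independent of $I$. By the condition on $H$, each $s\in B$ has at most one representation $s=H(a+1_U)$ with $|U|\le2R$. Put $t=\lceil r/2\rceil$. By Lemma 9, the probability that $\mathbf T$ differs from $\mathbf\Lambda_{a,u}$ at $s$ is at most
$$\mathbb P[|U\cap I|\ge t]\le\binom rt(2R/m)^t\le(8R/m)^t.$$
By a union bound over $B$, the distribution $F(u)$ is within total variation distance $\gamma$ of that of $M_a(\mathrm{Enc}(\mathbf T))$, with $a$ and $I$ random.

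The address $a'$ is also uniform and independent of $I$. By the same argument, $F(u')$ is within $\gamma$ of $M_{a'}(\mathrm{Enc}(\mathbf T))$. The two intermediate distributions are $\approx_{\epsilon,\delta}$ by the first assumption. Combining the three comparisons proves the lemma. ∎

We can now prove the main theorem. Its last item says that $u\mapsto M(\mathcal D_u)$ is private even though each coordinate of the true answer moves by up to $\Delta$.

**Theorem 11.** *There is a constant $C$ such that the following holds. Let $\alpha\ge4$ and $\Delta=\lfloor\alpha/2\rfloor$. Let $k,L$ be positive integers, $R=L\Delta$, and $m\ge(kR)^C$. There are a length $n\in[m,m^{CR}]$, a function $g:\{0,1\}^n\to[0,R]^k$, and input distributions $\mathcal D_u$ for $u\in\{0,\dots,L\}^k$ with these properties.*

1. *Each coordinate of $g$ has sensitivity 1 and a one-pass $\alpha$-approximation in space $\log^{O(1)}n$.*
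2. *On the support of $\mathcal D_u$, we have $g=\Delta u$.*
3. *Let $\epsilon\le1$, and let $M$ be an $(\epsilon,\delta)$-differentially private streaming algorithm of cost at most $m^{1/4}$. Then $M(\mathcal D_u)\approx_{\epsilon,\,\delta+m^{-1/4}}M(\mathcal D_{u'})$ whenever $\|u-u'\|_\infty\le1$.*

*Proof.* Let $r=1$ and $t=\lceil\log_2(m+1)\rceil$. Choose distinct nonzero $\xi_1,\dots,\xi_m\in\mathbb F_{2^t}$. Let the $i$-th column of $H$ be $(\xi_i,\xi_i^2,\dots,\xi_i^{4R})$ written in binary, so that $\ell=4Rt$. Any $4R$ columns are independent, by the Vandermonde determinant.

Take $b$ from Fact 3 with $N=kn_0$. The stream is
$$a,\ X^1,\dots,X^R,\ Y^1,\dots,Y^R,\qquad X^c,Y^c\in(\mathbb F_2^b)^N.$$
We define $g$ by (4) with $(\pi^{c,1},\dots,\pi^{c,k})=\mathrm{IP}(X^c,Y^c)$. The length of the stream is $n=m+2bRN=2^{\Theta(\ell)}=m^{\Theta(R)}$.

One bit of the stream affects at most one bit of the input of (4), so the sensitivity is still 1. To run the algorithm of Lemma 8 in one pass, we maintain $Ha$ while reading $a$. We then choose the queries and store the blocks of $X^c$ and $Y^c$ that they require. The final computation also fits in space $\ell^{O(1)}$, since distances and the sum defining $P_2$ can be evaluated by enumeration. As $\ell\le\log_2n$ and $\kappa+1=\Delta+2\le\alpha$, this proves item 1.

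Let $\mathcal S(a,\pi)$ be the random stream with address $a$ in which all $R$ pairs $(X^c,Y^c)$ equal one uniform pair $(X,Y)\in\mathrm{IP}^{-1}(\pi)$. Let $\mathcal D_u$ be the distribution of $\mathcal S(a,\mathrm{Enc}(\mathbf\Lambda_{a,u}))$ for uniform $a$. This gives item 2.

For item 3, put $M_a(\pi)=M(\mathcal S(a,\pi))$. The first assumption of Lemma 10 follows from the privacy of $M$. For the second, fix $a$ and the coins of $M$. Alice, holding $X$, and Bob, holding $Y$, can simulate $M$ by exchanging its memory. This takes at most $2m^{1/4}\le2bN$ bits, and the transcript determines the output. Applying Fact 3 and averaging over the coins gives the second assumption with $Q=O(m^{1/4})$ and $\gamma_0=1/N\le1/m$.

Lemma 10 therefore applies with
$$\gamma\le2/m+(R\log m)^{O(1)}m^{-1/2}.$$
For $C$ large enough, this is at most $m^{-1/4}/4$. Since $1+e^\epsilon\le4$, item 3 follows. ∎

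## 5 Algorithms with few queries

### 5.1 Randomized algorithms

A query algorithm has to read the address, so the address must be short. We compensate by splicing cones whose apexes are further apart.

**Lemma 12.** *There are constants $r_0$ and $c$ such that the following holds. Let $r\ge r_0$ be an integer, $\alpha\ge4r$, $\epsilon\le1/(10r)$, and $m\ge(\alpha/\epsilon)^2$. Some function of sensitivity 1 has an $\alpha$-approximation with $m^c$ queries, but no $(\epsilon,\epsilon)$-differentially private algorithm with at most $m^{r/16}$ queries and error below $\alpha/(120r\epsilon)$.*

*Proof.* Use (4) with $H$ the identity, $\ell=m$, $k=1$, $\Delta=\lfloor\alpha/2\rfloor$ and $L=\lfloor1/(10r\epsilon)\rfloor$. Then $\kappa+1\le\alpha$, so Lemma 8 gives the approximation. Also, $\alpha/(60r\epsilon)\le R\le\sqrt m/8$.

Given a private algorithm $M$, put $M_a(\pi)=M(a,\pi,\dots,\pi)$. Changing $r$ bits changes the output by at most $2r\epsilon$ in total variation. So Lemma 10 applies with privacy parameters $(0,2r\epsilon)$ and $\gamma_0=0$. For $r_0$ large enough,
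$$\gamma\le m^{O(1)}m^{r/8}m^{-r/4}\le1/m\le\epsilon/2.$$
Therefore $\mathrm{TV}(F(0),F(L))\le3r\epsilon L\le0.3$. By (1), the error of $M$ is at least $R/2$. ∎

The matching algorithm explores the inputs near $x$, flipping only bits that the given algorithm actually reads.

**Lemma 13.** *Let $g$ have sensitivity 1 and a $q$-query $\alpha$-approximation $A$. For every integer $r\ge1$ and $\epsilon\le1$, there is an $\epsilon$-differentially private algorithm with $(2qr)^{O(r)}$ queries and error $O\big(\alpha+\frac1\epsilon+\frac\alpha{r\epsilon}\big)$.*

*Proof.* Let $\mu(y)=\mathbb E[A(y)]$ and $\tau=1+2\alpha/r$, and define
$$h(x)=\max_y\big(\mu(y)-\tau|x-y|\big).$$
This function has sensitivity $\tau$. Since $|\mu-g|\le\alpha$, we also have $g-\alpha\le\mu\le h\le g+\alpha$. Moreover, $\mu(y)\le\mu(x)+2\alpha+|x-y|$, so no $y$ at distance $r$ or more does better than $x$. Fix a maximizer $y^*$ with $|x-y^*|<r$.

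We estimate $h(x)$ as follows. Start with $\mathcal N=\{x\}$ and perform $r$ rounds. In each round, run $A$ on every $y\in\mathcal N$ independently $3r^4$ times. For each position that these runs query, add to $\mathcal N$ the string $y$ with that position flipped. In the end, $|\mathcal N|\le K=(3r^4q+1)^r$. For each $y\in\mathcal N$, let $\hat\mu(y)$ be the mean of $Kr^2$ fresh runs, and put
$$\hat h=\max_{y\in\mathcal N}\big(\hat\mu(y)-\tau|x-y|\big).$$
A query to $y$ costs one query to $x$, so this takes $(2qr)^{O(r)}$ queries.

For the analysis, walk from $x$ towards $y^*$. In each step, flip the first position in which the current string differs from $y^*$ and which $A$ queries on the current string with probability at least $r^{-3}$. When no such position remains, call the current string $z$. The walk has fewer than $r$ steps, so $z\in\mathcal N$ except with probability $re^{-3r}\le r^{-2}$.

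With the same coins, the runs of $A$ on $z$ and $y^*$ differ with probability at most $r\cdot r^{-3}$. By the Cauchy–Schwarz inequality,
$$|\mu(z)-\mu(y^*)|\le r^{-1}\|A(z)-A(y^*)\|_2\le(2\alpha+r)/r=\tau.$$
Define $h'$ like $\hat h$, but with $\mu$ in place of $\hat\mu$. If $z\in\mathcal N$, then $0\le h(x)-h'\le\tau$, because $|x-z|\le|x-y^*|$. In any case, $0\le h(x)-h'\le2\alpha\le r\tau$. Hence $\|h'-h(x)\|_2\le\sqrt2\,\tau$. Bounding a maximum of squares by their sum gives
$$\|\hat h-h'\|_2^2\le K\cdot\frac{\alpha^2}{Kr^2}\le\frac{\tau^2}4.$$
Thus $\hat h$ is a $2\tau$-approximation of $h$. Lemma 1 makes it private, with total error $\alpha+O(\tau/\epsilon)$ for $g$. ∎

Let $E(q,Q,\alpha,\epsilon)$ be the supremum of the best error of an $\epsilon$-differentially private $Q$-query algorithm for $g$. The supremum is over all $n$ and all $g:\{0,1\}^n\to\mathbb R$ of sensitivity 1 that have a $q$-query $\alpha$-approximation.

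**Theorem 14.** *There is a constant $C$ such that for all $\alpha\ge1$, $\epsilon\le1/10$, $q\ge(\alpha/\epsilon)^C$ and $Q\ge q^C$,*
$$E(q,Q,\alpha,\epsilon)=\Theta\Big(\alpha+\frac1\epsilon+\frac\alpha\epsilon\cdot\frac{\log q}{\log Q}\Big).$$
*The lower bound also holds for $(\epsilon,\epsilon)$-differential privacy.*

*Proof.* For $r\le q$, Lemma 13 uses at most $q^{c'r}$ queries, for some constant $c'$. Taking $r=\min(\lceil\alpha\rceil,\lfloor\log Q/(c'\log q)\rfloor)$ gives the upper bound.

We prove the three terms of the lower bound separately. The sum of $\lfloor1/(10\epsilon)\rfloor$ bits can be computed exactly with $q$ queries, and by (1) it requires private error $\Omega(1/\epsilon)$. The function $\min(\sum_ix_i,\alpha)$ is $\alpha$-approximated by the constant 0. For large $n$, it requires error $\alpha/2$, because $Q$ queries cannot distinguish the zero string from a random string of weight $\lceil\alpha\rceil$.

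For the last term, take $c$ from Lemma 12, $m=\lfloor q^{1/c}\rfloor$ and $r=\lceil16\log Q/\log m\rceil=\Theta(\log Q/\log q)$. For $C$ large enough, $m\ge(\alpha/\epsilon)^2$ and $r\ge r_0$. If $r>\alpha/4$ or $r>1/(10\epsilon)$, then $\alpha/(r\epsilon)=O(\alpha+1/\epsilon)$ and we are done. Otherwise, Lemma 12 applies. ∎

### 5.2 Deterministic algorithms

The verifier in Theorem 6 is randomized, and the next theorem shows that this is necessary. Its proof is a fractional version of the classical argument that builds a decision tree by repeatedly querying certificates.

**Theorem 15.** *Let $g$ have sensitivity 1 and a deterministic $q$-query $\alpha$-approximation, where $q\ge1$. Then $g$ has a deterministic $q^3$-query $(2\alpha+1)$-approximation whose output has sensitivity 2. Adding $\mathrm{Laplace}(2/\epsilon)$ to it is $\epsilon$-differentially private.*

*Proof.* View each reachable leaf $\rho$ of the given tree as an assignment to at most $q$ positions, with output $v(\rho)$. Let $z(\rho,x)\in\{0,1\}^n$ indicate the assigned positions at which $\rho$ disagrees with $x$. Let $\mathcal W=\{w\in[0,1]^n:\sum_iw_i\le q\}$, and define
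$$\phi_x(w)=\min_\rho\big(v(\rho)+\langle w,z(\rho,x)\rangle\big),\qquad h(x)=\max_{w\in\mathcal W}\phi_x(w).$$
Since $w_i\le1$, the function $h$ has sensitivity 1.

We first show that $g-3\alpha\le h\le g+\alpha$. Let $\rho_x$ be the leaf reached by $x$. Choosing $\rho=\rho_x$ gives the upper bound. For the lower bound, let $w$ indicate the positions assigned by $\rho_x$. For any leaf $\rho$, the number $t=\langle w,z(\rho,x)\rangle$ counts the conflicts between $\rho$ and $\rho_x$. So there are inputs $y$ reaching $\rho$ and $y'$ reaching $\rho_x$ with $|y-y'|=t$. Hence
$$v(\rho)+t\ge g(y)-\alpha+t\ge g(y')-\alpha\ge g(x)-3\alpha.$$

We now approximate $h(x)$ by projected subgradient ascent, starting from $w_1=0$. In step $t$, find a leaf $\rho_t$ attaining $\phi_x(w_t)$, and query its positions to learn $z_t=z(\rho_t,x)$. Let $w_{t+1}$ be the Euclidean projection of $w_t+z_t/q$ onto $\mathcal W$. Projection onto $\mathcal W$ keeps zero coordinates zero, so $w_t$ is supported on positions already queried. Thus finding $\rho_t$ and $\phi_x(w_t)$ needs no queries, and each step costs at most $q$.

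Let $w^*$ attain $h(x)$. Then $h(x)\le v(\rho_t)+\langle w^*,z_t\rangle=\phi_x(w_t)+\langle w^*-w_t,z_t\rangle$. Since $\|z_t\|^2\le q$, we get
$$\|w_{t+1}-w^*\|^2\le\|w_t-w^*\|^2-\tfrac2q\big(h(x)-\phi_x(w_t)\big)+\tfrac1q.$$
Summing over $q^2$ steps and using $\|w^*\|^2\le q$ gives $\sum_t(h(x)-\phi_x(w_t))\le q^2$. Hence $\hat h(x)=\max_t\phi_x(w_t)$ lies in $[h(x)-1,h(x)]$. The output $\hat h(x)+\alpha$ has sensitivity 2 and is within $2\alpha+1$ of $g(x)$. ∎

## 6 Algorithms with polynomial running time

In this section we assume three standard primitives, all secure against polynomial-size circuits. We write $\approx_c$ for computational indistinguishability.

- *Indistinguishability obfuscation* (see [JLS21]). An efficient randomized map $\mathcal O$ turns any circuit into an equivalent one. If $K,K'$ are equivalent circuits of the same size, then $\mathcal O(K)\approx_c\mathcal O(K')$.
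- *Non-interactive witness-indistinguishable proofs for NP* (see [GOS12]), with no setup and a deterministic verifier. Honest proofs are accepted, and false statements have no accepted proof. Proofs generated from any two witnesses are indistinguishable.
- *An injective length-doubling pseudorandom generator* $\mathrm{PRG}$. One exists if one-way permutations do.

We also need the Parvaresh–Vardy codes [PV05]. Appendix A derives the following statement by the argument of [GUV09].

**Lemma 16.** *Fix an integer $\sigma\ge1$. For $\lambda\ge2$, let $r$ be the power of two in $[4\sigma\lambda^2,8\sigma\lambda^2)$. There are functions $c_f:\mathbb F_r\to\mathbb F_r^\sigma$, indexed by $f\in\mathbb F_r^\lambda$, and circuits of size $\mathrm{poly}(\lambda)$ for the following two tasks. The first is to compute $c_f$ from $f$. The second is, given $U\subseteq\mathbb F_r^{1+\sigma}$ with $|U|\le\lambda^\sigma$, to output a list containing every $f$ for which the graph of $c_f$ meets $U$ in at least $r/2$ points.*

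Fix an integer $j\ge3$, and let $\lambda$ be a large security parameter. Put $\sigma=2j$, take $r$ from Lemma 16, and set
$$\alpha=1/\epsilon=\lambda^j,\qquad m=r^{1+\sigma},\qquad\Delta=\lfloor\alpha/4\rfloor,\qquad L=\lfloor\alpha/(10r)\rfloor.$$
Then $r\le\Delta$, $\kappa=\Delta+r\le\alpha/2$, and $R=L\Delta\le\lambda^\sigma/2$. We identify $[m]$ with $\mathbb F_r^{1+\sigma}$ and use cones and splices with $H$ the identity.

For an integer-valued circuit $D$ on $\mathbb F_2^m$, let $K[a,v,D]$ be the circuit that outputs $D(s)$ if $|D(s)-\Lambda_{a,v}(s)|\le\kappa$, and $\Lambda_{a,v}(s)$ otherwise. We allow circuits $D$ up to a fixed polynomial size, large enough for the proof below, and pad all the circuits $K[a,v,D]$ to one size. Call $K[a,v,D]$ and $K[a',v',D']$ *compatible* if $|a-a'|+|v-v'|\le\kappa$.

Consider the following NP statement about three circuits: two of them are obfuscations of compatible circuits. A witness consists of two indices, the two triples $(a,v,D)$, and the coins of the obfuscator. Let $\mathrm{Seal}(K)$ consist of three independent obfuscations of $K$ and a proof of this statement that uses the indices $\{1,2\}$. This two-out-of-three technique is adapted from verifiable obfuscation [BGJS16].

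**Lemma 17.** *If $K$ and $K'$ are compatible and equivalent, then $\mathrm{Seal}(K)\approx_c\mathrm{Seal}(K')$.*

*Proof.* The current witness does not involve the coins of the remaining obfuscation. So that obfuscation can be changed from $K$ to $K'$, by the security of $\mathcal O$. At every stage any two indices give a witness, and we may switch witnesses by witness indistinguishability. Change the third obfuscation and switch to $\{2,3\}$. Change the first and switch to $\{1,3\}$. Change the second and switch to $\{1,2\}$. ∎

**Theorem 18.** *Assume the three primitives above, and fix $\zeta>0$. There are functions $g_\lambda$ of sensitivity 1 on $\mathrm{poly}(\lambda)$ bits and parameters $\alpha=1/\epsilon=\lambda^{\Theta(1)}$ with the following properties. The functions have a deterministic polynomial-time $\alpha$-approximation. Every polynomial-time $(\epsilon,\epsilon)$-differentially private algorithm for them has error greater than $\alpha/\epsilon^{1-\zeta}$ for all large $\lambda$.*

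*Proof.* Take $j\ge3$ with $2/j<\zeta$.

**The function.** Parse any string $\pi$ of the length of a seal as three circuits and a proof, reading malformed circuits as zero. If the proof is rejected, put $T_\pi=G_\pi=0$. Otherwise, let $T_\pi$ be the pointwise median of the circuits, and let $G_\pi$ be the first cone in the lexicographically first witness. Two of the circuits are within $2\kappa$ of $G_\pi$ everywhere, so $|T_\pi-G_\pi|\le2\kappa\le\alpha$. Define
$$g(a,\pi^1,\dots,\pi^R)=\frac1R\sum_cG_{\pi^c}(a).$$
As in Lemma 8, this has sensitivity 1. The average of the values $T_{\pi^c}(a)$ is a polynomial-time $\alpha$-approximation.

**Hiding a splice.** Let $a$ be uniform and $|v-v'|\le\Delta$. Independently, choose a uniform $f\in\mathbb F_r^\lambda$ and a uniform function $o:\mathbb F_r\to\mathbb F_r^\sigma$. Let $I$ be the graph of $o+c_f$, so $|I|=r$. This is the code-offset construction of [JW99]. Put $a'=a+1_I$, and let $T$ be the splice of $\Lambda_{a,v}$ and $\Lambda_{a',v'}$.

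For a string $w$, we define a circuit $D_w$ that contains $a,v,v',o,w$, but not $f$. On input $s=a+1_U$ with $|U|\le2R$, it applies Lemma 16 to the set $\{(y,z-o(y)):(y,z)\in U\}$. If the list contains some $\tilde f$ with $\mathrm{PRG}(\tilde f)=w$, it computes the graph of $o+c_{\tilde f}$ and evaluates the corresponding splice at $s$. In all other cases, it outputs $\Lambda_{a,v}(s)$.

A uniform $w$ is outside the range of $\mathrm{PRG}$ except with negligible probability, and then $D_w$ computes $\Lambda_{a,v}$. On the other hand, $D_{\mathrm{PRG}(f)}$ computes $T$. Indeed, by injectivity it can only find $\tilde f=f$, and by Lemmas 9 and 16 it does find $f$ wherever $T(s)\ne\Lambda_{a,v}(s)$. Therefore, jointly with $a$,
$$\mathrm{Seal}(K[a,v,\Lambda_{a,v}])\approx_c\mathrm{Seal}(K[a,v,D_w])\approx_c\mathrm{Seal}(K[a,v,D_{\mathrm{PRG}(f)}])\approx_c\mathrm{Seal}(K[a,v,T]).\tag{5}$$
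The middle step uses pseudorandomness, and the others use Lemma 17.

Since $a'$ is uniform and independent of $(o,f)$, the same argument gives (5) for $(a',v')$, jointly with $a'$. Finally, $K[a,v,T]$ and $K[a',v',T]$ are compatible, and by Lemma 9 both compute $T$. Their seals are thus indistinguishable, even given $a$ and $a'$.

**The lower bound.** Let $M$ be private and run in polynomial time. Give it a uniform $a$ and $R$ copies of one sample of $\mathrm{Seal}(K[a,v,\Lambda_{a,v}])$. On such an input, $|g-v|\le\alpha$. Let $p_v$ be the probability that the output is at least $R/2$.

To compare $p_v$ with $p_{v'}$, first pass to the seal of the splice by (5). Next change the address from $a$ to $a'$, which costs at most $2r\epsilon$ by privacy. Then pass to $\mathrm{Seal}(K[a',v',T])$ and apply (5) for $(a',v')$ in reverse. We get $|p_v-p_{v'}|\le2r\epsilon+\lambda^{-\omega(1)}$. The negligible term is uniform in $v$ and $v'$, since security holds against circuits.

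Summing over $L$ steps gives $|p_0-p_R|\le1/5+o(1)$. Error below $R/2-\alpha$ would give $p_R-p_0\ge1/3$. So the error is at least $R/2-\alpha=\Omega(\alpha^{2-2/j})$, which exceeds $\alpha^{2-\zeta}=\alpha/\epsilon^{1-\zeta}$ for large $\lambda$. ∎

## 7 Implications of our results

We now derive streaming lower bounds from Theorem 11. Throughout, $\alpha\ge4$, so $\Delta\ge\alpha/3$. Call a function on $\{0,1\}^n$ *$\alpha$-easy* if each coordinate has sensitivity 1 and a one-pass $\alpha$-approximation in space $\log^{O(1)}n$. In each proof we choose $k$ and $L$, take any sufficiently large $m$, and rule out algorithms of cost at most $m^{1/4}=n^{\Omega(1/R)}$.

### 7.1 One value

**Corollary 19.** *Let $\epsilon\le1/10$. For infinitely many $n$, there is an $\alpha$-easy $g:\{0,1\}^n\to\mathbb R$ for which every $(\epsilon,\epsilon)$-differentially private streaming algorithm with error below $\alpha/(120\epsilon)$ has cost $n^{\Omega(\epsilon/\alpha)}$.*

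*Proof.* Take $k=1$, $L=\lfloor1/(10\epsilon)\rfloor$ and $m\ge\epsilon^{-4}$. By Theorem 11, $\mathrm{TV}(M(\mathcal D_0),M(\mathcal D_L))\le3\epsilon L\le0.3$. By (1), the error is at least $R/2\ge\alpha/(120\epsilon)$. ∎

Lemma 1 achieves error $O(\alpha/\epsilon)$ in polylogarithmic space, so the bound on the error is tight. In the notation of [Tět22], private accuracy $\rho$ costs $T(n,\Theta(\epsilon\rho))$, where $T(n,\cdot)$ is the non-private complexity. The corollary shows that no general bound polynomial in $T(n,121\epsilon\rho)$ and $\log n$ is possible.

The parameters may also grow. For $\alpha=1/\epsilon=K$ and $m=2^{K^2}$, error $K$ is possible in space $\mathrm{poly}(K)$ without privacy. Error $O(K)$ is possible with privacy and unlimited space. With privacy, error below $K^2/120$ has cost $2^{\Omega(K^2)}$.

### 7.2 Small failure probability

**Corollary 20.** *Let $\epsilon\le1$ and $\beta\le1/16$. There is $E=\Theta(\alpha\log(1/\beta)/\epsilon)$ such that, for infinitely many $n$, some $\alpha$-easy $g:\{0,1\}^n\to\mathbb R$ has the following property. Every $(\epsilon,\epsilon\beta)$-differentially private streaming algorithm that is within $E$ of $g$ with probability $1-\beta$ on every input has cost $n^{\Omega(1/E)}$.*

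*Proof.* Take $k=1$, $L=\lfloor\epsilon^{-1}\ln\frac1{4\beta}\rfloor$, $E=R/3$ and $m\ge(\epsilon\beta)^{-4}$. Consecutive output distributions are then $\approx_{\epsilon,2\epsilon\beta}$. Applying this $L$ times to the event that the output is below $R/2$ gives $1-\beta\le e^{\epsilon L}(\beta+2\beta)\le3/4$, a contradiction. ∎

By Hoeffding's inequality, the error in Lemma 8 is subexponential with scale $O(\alpha)$. So the corollary matches the upper bound of [Tět22] for subexponential errors.

### 7.3 Many values

**Corollary 21.** *Let $\epsilon\le\min(1,\sqrt k/100)$. There is $E=\Theta(\alpha\sqrt k/\epsilon)$ such that, for infinitely many $n$, some $\alpha$-easy $g:\{0,1\}^n\to\mathbb R^k$ has the following property. Every $(\epsilon,\epsilon/\sqrt k)$-differentially private streaming algorithm with error $E$ in each coordinate has cost $n^{\Omega(1/E)}$.*

*Proof.* We use a correlation argument in the style of fingerprinting [BUV14]. Take $L=\lfloor\sqrt k/(100\epsilon)\rfloor$, $E=R/10$ and $m\ge(\sqrt k/\epsilon)^4$. Theorem 11 then gives closeness with parameters $\epsilon$ and $\delta'=2\epsilon/\sqrt k$.

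Let $u\in\{0,\dots,L-1\}^k$ and $\xi\in\{0,1\}^k$ be uniform and independent, and put $\theta_j=2\xi_j-1$. Let $y$ and $y'$ be the outputs on $\mathcal D_{u+\xi}$ and $\mathcal D_u$, divided by $R$ and clipped to $[0,1]^k$. Put $\psi_j(i)=\mathbb E[y_j\mid u_j+\xi_j=i]$. Accuracy gives $\psi_j(L)\ge0.6$ and $\psi_j(0)\le0.4$. By telescoping,
$$\mathbb E\langle\theta,y\rangle=\sum_j\frac{\psi_j(L)-\psi_j(0)}{2L}\ge\frac k{10L}.$$
On the other hand, $y'$ is independent of $\theta$, so $\mathbb E\langle\theta,y'\rangle=0$ and $\mathbb E|\langle\theta,y'\rangle|\le\sqrt k$. For fixed $u$ and $\xi$, apply the closeness of $y$ and $y'$ to the positive and negative parts of $\langle\theta,\cdot\rangle$, which are at most $k$. Averaging gives
$$\mathbb E\langle\theta,y\rangle\le(e^\epsilon-1)\sqrt k+2\delta'k\le6\epsilon\sqrt k.$$
Hence $L\ge\sqrt k/(60\epsilon)$, a contradiction. ∎

Median amplification followed by the Gaussian mechanism gives error $O(\alpha\sqrt{k\log(1/\delta)}/\epsilon)$ in each coordinate, in small space. So this bound is tight up to the factor $\sqrt{\log(1/\delta)}$.

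## 8 Open problems

**Natural problems.** Does a natural streaming or sublinear-time problem of low sensitivity require error $\Omega(\alpha/\epsilon)$? Problems whose complexity jumps at a fixed approximation ratio are candidates.

**The exponent for space.** Corollary 19 gives cost $n^{\Omega(\epsilon/\alpha)}$. Can the exponent be made an absolute constant?

**Deterministic streaming algorithms.** Theorem 15 bounds queries only, and Theorem 18 conditionally rules out its analogue for running time. Does it have an analogue for space?

**Very few queries.** Theorem 14 assumes $q\ge\mathrm{poly}(\alpha/\epsilon)$. For smaller $q$, can every randomized algorithm be made private with error $O(\alpha)+\mathrm{poly}(q)/\epsilon$ and $\mathrm{poly}(q/\epsilon)$ queries?

## A Deferred proofs

*Proof of Lemma 1.* Let $h$ be the approximated function, $f$ the density of $Y$, and $x,x'$ neighbors. Let $X$ be either $A(x)-h(x)$ or $A(x')-h(x)$. In both cases, $\|X\|_2\le\sigma+\tau=\epsilon s/4$. The density of $X+Y$ at $y$ is $\mathbb E[f(y-X)]$. Since $1+|u+v|\le(1+|u|)(1+|v|)$, we have
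$$(1+|X|/s)^{-2}\le f(y-X)/f(y)\le(1+|X|/s)^2.$$
By the inequalities of Jensen and Minkowski, the expectation of the middle term lies between $(1+\epsilon/4)^{-2}$ and $(1+\epsilon/4)^2$. The two output densities therefore have ratio at most $(1+\epsilon/4)^4\le e^\epsilon$. Finally, $\mathbb P[|Y|>t]=(1+t/s)^{-1}$. ∎

*Proof of Lemma 16.* Fix an irreducible $\Phi\in\mathbb F_r[Y]$ of degree $\lambda$, and view $f$ as a polynomial of degree below $\lambda$. Put $f_i=f^{\lambda^i}\bmod\Phi$ and $c_f(y)=(f_0(y),\dots,f_{\sigma-1}(y))$.

Given $U$, solve a linear system to find a nonzero polynomial $\Psi(Y,Y_0,\dots,Y_{\sigma-1})$ that vanishes on $U$, with degree below $\lambda^2$ in $Y$ and below $\lambda$ in each $Y_i$. This is possible because $\lambda^{\sigma+2}>|U|$. Divide $\Psi$ by $\Phi(Y)$ as many times as possible. It still vanishes on $U$, since $\Phi$ has no root in $\mathbb F_r$.

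Suppose the graph of $c_f$ meets $U$ in at least $r/2$ points. The polynomial $\Psi(Y,f_0(Y),\dots,f_{\sigma-1}(Y))$ has degree below $(1+\sigma)\lambda^2\le r/2$, so it is zero. Hence $f$ is a root of $\Psi(Y,X,X^\lambda,\dots,X^{\lambda^{\sigma-1}})$, viewed as a polynomial in $X$ over the field $\mathbb F_r[Y]/\Phi$. This polynomial has degree below $\lambda^\sigma$. It is nonzero, because $\Phi$ does not divide $\Psi$ and distinct monomials in the $Y_i$ give distinct powers of $X$. In characteristic two, Berlekamp's algorithm finds its roots in deterministic polynomial time. ∎
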